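\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hn}{{\mathbb H}^n}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\e}{{\rm e}}
\newcommand{\I}{{\rm i}}
\newcommand{\rd}{{\,\rm d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Cloaking on Heisenberg groups]{Smooth cloaking and non-uniqueness in the Calder\'on problem on Heisenberg groups of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every Heisenberg group $\Hn$ a potential can be hidden exactly from exterior measurements by surrounding it with a smooth real potential. Consequently, the full Dirichlet-to-Neumann map of the sub-Laplacian determines neither a potential nor a scalar conductivity. This holds in every dimension, on every bounded domain, and for smooth coefficients arbitrarily close to the constant ones.
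\end{abstract}

\maketitle

\section{Introduction}

Let $\Hn=\R^{2n+1}$ be the Heisenberg group. Its horizontal gradient is $\nabla_H=(X_j,Y_j)_{j=1}^n$, and its sub-Laplacian is
\[
\cL=\sum_{j=1}^n(X_j^2+Y_j^2),\qquad X_j=\partial_{x_j}+2y_j\partial_s,\quad Y_j=\partial_{y_j}-2x_j\partial_s .
\]
Let $\Omega\subset\Hn$ be a bounded domain, and let $q$ be a bounded real potential for which zero is not a Dirichlet eigenvalue of $-\cL+q$. The Dirichlet-to-Neumann map is defined by
\begin{equation}\label{DN}
\langle\Lambda_q\phi,\phi'\rangle=\int_\Omega(\nabla_Hu\cdot\nabla_H\phi'+qu\phi').
\end{equation}
Here $\phi,\phi'$ belong to the horizontal Sobolev space $S^{1,2}(\Omega)$, and $u$ solves $(-\cL+q)u=0$ with $u-\phi\in S_0^{1,2}(\Omega)$. The Calder\'on problem asks whether $\Lambda_q$ determines $q$. The same question arises for the conductivity $\gamma$ in $\operatorname{div}_H(\gamma\nabla_Hu)=0$.

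For the Euclidean Laplacian and smooth potentials the answer is yes, by Sylvester and Uhlmann \cite{SU} in dimension at least three and by Bukhgeim \cite{Bu} in the plane. Euclidean counterexamples are known for degenerate anisotropic conductivities \cite{GLU} and for rough scalar ones \cite{OA,CJLT}. On $\Hn$ the problem was studied by Dairbekov \cite{Da}. He proved that the linearization at $q=0$ is injective and that $\Lambda_q$ determines the boundary jet of a smooth potential. He also obtained uniqueness in several classes, among them potentials independent of $s$ and potentials whose difference is quasianalytic in one direction. Uniqueness for general potentials is left open in \cite{Da}, even in the smooth case. Unique continuation can fail for sums of squares with smooth potentials \cite{Ba}, but this concerns a single solution, whereas $\Lambda_q$ involves all of them.

We prove two results, both for all $n\geq1$. The first is a cloaking theorem (Theorem~\ref{thm cloak}): behind a suitable smooth layer, any small potential, or any nonnegative potential below a prescribed bound, can be cancelled exactly by a smooth modification of the layer. The second is a negative answer to the Calder\'on problem, for potentials and for conductivities (Theorem~\ref{thm Calderon}). In particular, the Sylvester--Uhlmann theorem has no analogue for $n\geq2$, although in these dimensions its complex geometrical optics solutions do give uniqueness among $s$-independent potentials. We do not decide whether $\Lambda_q=\Lambda_0$ forces $q=0$.

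At frequency $\lambda$ in the central variable, $-\cL$ is a Landau Hamiltonian with field proportional to $\lambda$, and its Green function decays like $\e^{-c|\lambda|d^2}$ at distance $d$. It is known that weak scatterers can destroy such Gaussian decay; see Khaetskii and Shklovskii \cite{KS} and Erd\H{o}s \cite{Er}. We use chains of weak scatterers as wires. They carry all the data of a solution of frequency $K$ around a thin shell, with a loss $\exp(-K^{1-\varepsilon})$ in place of $\exp(-cK)$. We then remove the scattered field in a sequence of shells. This last step, and the addition of a variable in the proof of Proposition~\ref{prop}, follow ideas of Lebeau and Robbiano \cite{LR}.

All potentials are real and smooth from now on, so all solutions are smooth by H\"ormander's theorem \cite{Ho}. The letters $c,C$ denote positive constants that depend only on $n$ unless stated otherwise. We abbreviate $X\leq CY$ to $X\lesssim Y$, and $X\lesssim Y\lesssim X$ to $X\approx Y$.

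\section{Cloaking by smooth potentials}

Let $q_1,q_2$ be supported in a compact set $Z\subset\Hn$. We say that $q_2$ \emph{imitates} $q_1$ outside $Z$ if, for every solution of $(-\cL+q_1)u_1=0$ on an open set containing $Z$, there is a solution of $(-\cL+q_2)u_2=0$ on the same set with $u_2=u_1$ outside $Z$.

\begin{theorem}[Smooth cloaking]\label{thm cloak}
Let $n\geq1$.

{\rm(a)} Every nonempty open subset of $\Hn$ contains a compact set $Z$ and a nonempty open set $U\subset Z$ with the following property. Given $k\geq0$ and $\delta>0$, there are $\delta'>0$ and a smooth $q$ supported in $Z\setminus U$ such that, for every $f\in C_c^\infty(U)$ with $\|f\|_\infty\leq\delta'$,
\begin{equation}\label{imitate}
q+f+g\ \text{ imitates }\ q\ \text{ outside }Z
\end{equation}
for some smooth $g$ supported in $Z\setminus U$. Moreover, $\|q\|_{C^k}+\|g\|_{C^k}\leq\delta$.

{\rm(b)} Let $U\subset\Hn$ be bounded and open, and let $M_0>0$. There are a compact set $Z\supset U$ and a smooth $q$ supported in $Z\setminus U$ such that every $f\in C_c^\infty(U)$ with $0\leq f\leq M_0$ satisfies \eqref{imitate} for some smooth $g$ supported in $Z\setminus U$.
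\end{theorem}

\subsection{An estimate for products of solutions}

We work on the unit sphere $\Sp\subset\C^{n+1}$. Let $L$ be its conformal sub-Laplacian, normalized so that $G=L^{-1}$ has the kernel
\[
G(x,x')=|1-x\cdot\overline{x'}|^{-n}.
\]
The operator $L$ is real, symmetric and unitarily invariant, and $L1=c_0>0$. We denote points of $\Hn$ by $(\zeta,s)\in\C^n\times\R$ and put
\[
\eta=|\zeta|^2-\I s,\qquad \kappa=|1+\eta|^{-n},\qquad \mathcal{C}(\zeta,s)=\frac{(2\zeta,1-\eta)}{1+\eta}.
\]
The Cayley transform $\mathcal C$ maps $\Hn$ onto $\Sp$ minus a point, and
\begin{equation}\label{Cayley}
\kappa^{1+2/n}(Lu)\circ\mathcal{C}=-c\,\cL(\kappa\,u\circ\mathcal{C}),\qquad G(\mathcal{C}(\zeta,s),\mathcal{C}(0))=2^{-n}\kappa^{-1}|\eta|^{-n}.
\end{equation}
For these facts see \cite{Fo,JL}. The identities \eqref{Cayley} persist when $\mathcal C$ is followed by a unitary map.

If $q\geq-c_0/2$, then $(L+q)u>0$ at a positive local maximum of $u$. Hence $L+q$ obeys the maximum principle, and the symmetric operator $G_q=(L+q)^{-1}$ has norm at most $2/c_0$ with respect to the supremum norm.

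We use the coordinates
\[
x=\e^{\I t}\big(z,\sqrt{1-|z|^2}\big),\qquad z\in\C^n,\quad |z|<1,\quad t\in\R/2\pi\Z,
\]
and write $x=(z,t)$. Surface measure is $\rd z\rd t$, and $L$ commutes with $\partial_t$. Distances and convolutions are Euclidean in these coordinates. Fix an even smooth $\chi\geq0$ of integral one supported in the unit ball of $\R^{2n+1}$, and let $\chi_\tau=\tau^{-2n-1}\chi(\cdot/\tau)$. For a function $F(x,x')$ we set
\[
E(r)=\{(z,t):|z|\leq r\},\qquad\|F\|_r=\sup_{E(r)\times E(r)}|F|,\qquad F^\Delta(x)=F(x,x).
\]
For a large parameter $K$ we put
\[
\varepsilon=\frac1{400n(n^2+2)},\qquad\ell=(\log K)^{-3},\qquad\tau=\exp(-K^{1-\varepsilon/2}).
\]
Theorem~\ref{thm cloak} will be deduced from the next estimate. What matters is that the factor $\tau^{-1}$ is subexponential in $K$.

\begin{proposition}\label{prop}
Let $K$ be sufficiently large, and let $1/3\leq r_-<r_+\leq1/2$ with $r_+-r_-\geq\ell$. There are a compact set $A$, whose $2\tau$-neighbourhood lies in the shell $\{r_-<|z|<r_+\}$, and a smooth potential $p$ supported in $A$, with $\|p\|_{C^k}\leq C_k/K$ for all $k$, such that the following holds. Suppose that $q\geq-c_0/2$ and that $q=p$ in the shell. Let $F(x,x')=\sum_iu_i(x)u_i'(x')$ be a finite sum, symmetric in $(x,x')$, where $u_i,u_i'$ solve $(L+q)u=0$ near $E(r_+)$. Then
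\begin{equation}\label{main}
\|F\|_{r_-}\leq\tau^{-1}\|\chi_\tau*F^\Delta\|_{L^\infty(A)}+\e^{-K}\|F\|_{r_+}.
\end{equation}
\end{proposition}

We need three standard tools.

\smallskip
(T1) \emph{Analyticity.} If $Lu=0$ in a ball of radius $R\leq1/4$ centred in $E(1/2)$, then $u$ extends holomorphically to the concentric complex ball of radius $cR^2$, where it is bounded by $R^{-C}\sup|u|$. To see this, write $\phi u=G([L,\phi]u)$ with a cutoff $\phi$, integrate by parts, and use $|1-x\cdot\overline{x'}|\gtrsim|x-x'|^2$.

(T2) \emph{The two-constants theorem.} Let $\phi$ be holomorphic in $|s|<R$, with $|\phi|\leq M$ and $M\geq1$. If $|\phi|\leq1$ on $(-R,R)$, then $|\phi(s)|\leq M^{C|s|/R}$. If $|\phi|\leq1$ on $(-R,0]$, then $|\phi(s)|\leq M^{C\sqrt{|s|/R}}$. If $|\phi|\leq\delta\leq1$ on $[-R_1,R_1]$, where $R_1\leq R/4$, then $|\phi|\leq\delta^\theta M$ for $|s|\leq R/2$, with $\theta\approx1/\log(R/R_1)$.

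(T3) \emph{The three-spheres inequality} \cite[Theorem 4.1]{ARRV}. Let $u$ solve a uniformly elliptic equation in divergence form, with a real symmetric Lipschitz coefficient matrix and a bounded real potential. For concentric balls of sufficiently small radii $R_1<R_2$,
\[
\|u\|_{L^2(B_{R_2})}\leq C(R_2/R_1)^C\|u\|_{L^2(B_{R_1})}^{\theta}\|u\|_{L^2(B_{CR_2})}^{1-\theta},\qquad\theta\approx1/\log(2R_2/R_1).
\]
The constants depend only on the dimension and the bounds for the coefficients.

\subsection{Construction of the potential}

From here until the end of the proof of Proposition~\ref{prop}, $K$ is large and $o(1)$ refers to $K\to\infty$. Set
\begin{gather*}
a=K^{-4\varepsilon},\quad T=a^{-n^2-2}=K^{1/(100n)},\quad h=TK^{-1+3\varepsilon},\quad J=\lfloor T/h\rfloor,\quad P=K^\varepsilon,\\
B=\lceil K^{1+\varepsilon}\rceil,\quad\nu=\lceil P/h^2\rceil,\quad S=K^{1-\varepsilon},\quad\rho=K^{-10},\quad m=\e^{-\sqrt P}.
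\end{gather*}
A wire will have length about $T$ and will consist of $J$ scatterers at distance about $h$. It will carry signals of bandwidth $B$ at frequencies near $\nu$. Note that
\[
K^{-1}\leq h\leq T^2/K,\qquad JP\leq K^{1-2\varepsilon},\qquad K^{19/10}\leq\nu=o(K^2).
\]
Choose a prime $N\in[1/a,2/a]$, and choose $r$ within $\ell/10$ of $(r_-+r_+)/2$ with $Nr^2\in\Z$. Put
\[
\Sigma=\{(z,t):|z|=r\},\qquad E=E(r+\rho),\qquad A=\{(z,t):||z|-r|\leq\ell/4\}.
\]

\subsubsection*{The Green function at fixed frequency}
For $|z|,|y|\leq1/2$ let
\[
\omega(z,y)=z\cdot\overline y+\sqrt{1-|z|^2}\sqrt{1-|y|^2}.
\]
Then $|\omega|\geq1/2$ and $1-|\omega|^2\approx|z-y|^2$. Write $(1-X)^{-n/2}=\sum_k\gamma_kX^k$, so that $\gamma_k\approx(1+k)^{n/2-1}$. Expanding $|1-\omega\e^{\I t}|^{-n}$, we see that $G$ acts on functions $\e^{\I\lambda t}\phi(z)$, $\lambda\geq0$, through the kernel
\[
G^\lambda(z,y)=\omega^\lambda\,b_\lambda(|\omega|^2),\qquad b_\lambda(X)=2\pi\sum_{k\geq0}\gamma_k\gamma_{k+\lambda}X^k.
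\]
Assume $|\lambda-\nu|\leq K^{5/4}$, and put $D(z,y)=-\lambda\log|\omega(z,y)|$. Then $D\approx P|z-y|^2/h^2$. More precisely,
\begin{equation}\label{D}
\begin{gathered}
D(z,y)=\tfrac\lambda2Q_y(z-y)+O(\lambda|z-y|^3),\\
Q_y(v)=|v|^2+\frac{(\re v\cdot\overline y)^2}{1-|y|^2}-(\im v\cdot\overline y)^2.
\end{gathered}
\end{equation}
The function $\log b_\lambda(X)$ is increasing, convex in $\log X$, and $O(\log K)$ for $1-X\geq K^{-5}$. For $|z-y|\geq K^{-2}$ we therefore have
\begin{equation}\label{G1}
\log|G^\lambda|=-D+O(\log K),\qquad\frac{b_\lambda'}{b_\lambda}(|\omega|^2)\lesssim\frac{\log K}{|z-y|^2},\qquad|\nabla G^\lambda|\leq K^3|G^\lambda|.
\end{equation}
By Stirling's formula, $\gamma_{k+\lambda}/\gamma_{k+\nu}=1+o(1)$ uniformly in $k$, also for complex $\lambda$. So $|G^\lambda|=|\omega|^\lambda b_\lambda(|\omega|^2)$ extends holomorphically to the disc $|\lambda-\nu|\leq K^{5/4}$, and there
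\begin{equation}\label{G2}
|\omega|^\lambda b_\lambda(|\omega|^2)=(1+o(1))|G^\nu(z,y)|\qquad\text{if }0<|z-y|\leq T^7h.
\end{equation}

\subsubsection*{The wires}
For $0\leq s\leq T$ let $\Gamma(s)=\varrho(s)\e^{\I\varphi(s)}V(s)$, with smooth factors chosen as follows.
\begin{itemize}
\item $\varrho(0)=r$ and $-1\leq\varrho'\leq-T^{-2}$, with $\varrho'=-1$ on $[0,2/T]$ and $\varrho'=-T^{-2}$ on $[3/T,T]$. Also $|\varrho''|\lesssim T$.
\item $\varphi=0$ on $[0,1/T]$ and $0\leq\varphi'\leq1$, with $\varphi'=1$ on $[2/T,T]$. Also $|\varphi''|\lesssim T$.
\item $V(s)\in\mathrm U(n)$, $V=1$ on $[0,1]$, $\|V'\|\leq1/2$ and $\|V''\|\lesssim1$. The path $V$ rests for a time $4\pi N$ at each element of an $a$-net of $\mathrm U(n)$.
\end{itemize}
The last requirement takes time $O(Na^{-n^2})=o(T)$, so it can be met. We have $r-4/T\leq\varrho\leq r$, $\|\Gamma''\|\lesssim T$, and $|\Gamma'\xi|\approx1$ for every unit vector $\xi\in\C^n$.

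Let $\Xi$ be a maximal $T^6h$-separated set of unit vectors. The \emph{wire} with label $\xi\in\Xi$ is the sequence
\[
z_{\xi,j}=\Gamma(jh)\xi,\qquad1\leq j\leq J.
\]
It starts radially and then spirals slowly inwards. Fix a smooth $\psi\geq0$ of integral one supported in $\{1/2<|z|<1\}$, let $\psi_y(z)=\rho^{-2n}\psi((z-y)/\rho)$, and put
\[
w_1(z)=m\sum_{\xi,j}\psi_{z_{\xi,j}}(z).
\]

\subsubsection*{The inputs}
Let $\mathcal Y$ be a maximal $K^{-1-\varepsilon}$-separated subset of $\{y\in\C^n:|y|=r\}$. By greedy colouring, split it into $T^7h$-separated classes $\mathcal Y_\alpha$, where $1\leq\alpha\leq K^{1/5}$. To the class $\mathcal Y_\alpha$ we assign the frequency $\nu_\alpha=\nu+5\alpha B$.

For $y\in\mathcal Y$ let $\xi(y)\in\Xi$ maximize $|\omega(z_{\xi,1},y)|$. Then $|z_{\xi(y),1}-y|\lesssim T^6h$, and $\xi(y)$ also maximizes $|G^\lambda(z_{\xi,1},y)|$ for each $\lambda\geq0$. Put
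\[
m_y=\frac{\e^{-\sqrt K}}{|G^\nu(z_{\xi(y),1},y)|},\qquad w_{2,\alpha}=\sum_{y\in\mathcal Y_\alpha}m_y\psi_y,\qquad w_2=\sum_\alpha2\cos(\nu_\alpha t)\,w_{2,\alpha}(z).
\]
Since $m_y\leq\exp(-\sqrt K+CPT^{12})$, we have $\sum_\alpha\|w_{2,\alpha}\|_\infty\leq1$.

\subsubsection*{The detectors}
Let $\mathcal X$ be the set of all points $(z_{\xi,j},2\pi k/\lceil K^2\rceil)$ with $k\in\Z$. Put
\[
\beta=\e^{-20S},\qquad m_*=K^{-S},\qquad w_3=m_*\sum_{x_0\in\mathcal X}\chi_\beta(\cdot-x_0).
\]
The potential in Proposition~\ref{prop} is
\[
p=w_1+\e^{-S}w_2+w_3.
\]
It is supported in $A\cap E$, and each of its $C^k$ norms decays faster than any power of $K$. Moreover, $\|w_1\|_\infty\leq K^Cm$ and $\|w_3\|_\infty\leq\e^{-2S}$.

\subsection{Transmission and detection}

Let $q$ be as in Proposition~\ref{prop}. For a complex-valued solution of $(L+q)u=0$ near $E(r_+)$ we define
\[
\|u\|_*=\sup_E|u|+\e^{-K}\sup_{E(r_+)}|u|.
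\]
Let $\Pi$ be the projection onto the $t$-frequencies $|\mu|\leq B$. Put
\[
u^\sharp=u+G(pu),\qquad\cR u=(1-G_{w_1}w_1)\Pi u^\sharp,\qquad\cA_\alpha u=G_{w_1}\big(\e^{\I\nu_\alpha t}w_{2,\alpha}\cR u\big).
\]
We have $Lu^\sharp=0$ in the shell, and $w_1$ does not depend on $t$. So $\cR u$ has frequencies $|\mu|\leq B$ and solves $(L+w_1)\cR u=0$ in the shell. The frequencies of $\cA_\alpha u$ lie in $\nu_\alpha+[-B,B]$.

\begin{lemma}\label{lem band}
If $\|u\|_*\leq1$, then for every fixed $C'$,
\begin{align}
u&=\cR u-\e^{-S}G_{w_1}(w_2\cR u)+O(\e^{-2S})&&\text{on }A,\label{Born}\\
|\cR u(z,t)|&\leq\exp\big(O(K\sqrt a/\ell)\big)&&\text{if }||z|-r|\leq C'a,\label{growth}\\
\cR u(z,t)&=\cR u(y,t)+O(K^{-7})&&\text{if }y\in\mathcal Y,\ |z-y|\leq\rho,\label{const}\\
\sup_E|u|&\leq\sup_{y\in\mathcal Y,\,t}|u(y,t)|+o(1).\label{sample}
\end{align}
\end{lemma}

\begin{proof}
We have $|u^\sharp|\leq2$ on $E$. By (T1), $u^\sharp$ is holomorphic and bounded by $\e^{2K}$ in a complex $c\ell^2$-neighbourhood of $A$. Since $\ell^2B/K\to\infty$, it follows that $|u^\sharp-\Pi u^\sharp|\leq\e^{-K}$ on $A$. The resolvent identity $(1-G_{w_1}w_1)G=G_{w_1}$ now gives
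\[
\cR u=u+G_{w_1}\big((\e^{-S}w_2+w_3)u\big)+O(\e^{-K})\qquad\text{on }A.
\]
One iteration yields \eqref{Born}.

On $A$, both $u$ and $\cR u$ differ from $u^\sharp$ by $O(K^{-10})$. Apply (T2) to $u^\sharp$ along radial lines in $z$. This gives \eqref{growth}. With Cauchy's estimate, it also bounds the radial derivative of $u^\sharp$ on $A\cap E$ by $CK^2/\ell^2$. Along great circles of the spheres $|z|=\mathrm{const}$, the same argument bounds the tangential derivatives by $CK/\ell^2$. These bounds imply \eqref{const}. They also imply \eqref{sample}, because $\sup_E|u|$ is attained on $\partial E$ and $\mathcal Y$ is $K^{-1-\varepsilon}$-dense in $\{|y|=r\}$.
\end{proof}

Given $y\in\mathcal Y_\alpha$, we write $z_0=y$ and $z_j=z_{\xi(y),j}$. For $1\leq j\leq J$ we put
\[
\Theta_j=\sum_{i=0}^{j-1}\arg\omega(z_{i+1},z_i),\qquad\sigma_j(\mu)=m_y(-m)^{j-1}\prod_{i=0}^{j-1}|G^{\nu_\alpha+\mu}(z_{i+1},z_i)|.
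\]
By \eqref{G1} and \eqref{G2}, $\sigma_j$ extends holomorphically to $|\mu|\leq3B$, and there
\begin{equation}\label{sigma}
\exp(-CK^{1-2\varepsilon})\leq|\sigma_j(\mu)|\leq1.
\end{equation}
The next lemma says that the wire carries the function $\cR u(y,\cdot)$ to the vicinity of every point of $\{|z|=r\}$, with approximately every shift in $t$. A hat denotes Fourier coefficients in $t$.

\begin{lemma}\label{lem wire}
Let $y\in\mathcal Y_\alpha$. Every point of $\Sigma$ lies within $C_1a$ of some $(z_j,\Theta_j)$, where $C_1$ depends only on $n$. If $\|u\|_*\leq1$, then for $1\leq j\leq J$,
\begin{equation}\label{wire}
\cA_\alpha u(z_j,t)=\sum_{|\mu|\leq B}\sigma_j(\mu)\,\e^{\I(\nu_\alpha+\mu)(t+\Theta_j)}\Big(\widehat{\cR u}(y,\mu)+O(K^{-5})\Big),
\end{equation}
with errors independent of $t$.
\end{lemma}

\begin{proof}
1. Let $|z'|=r$. On one of the resting intervals of $V$ we have $|rV\xi(y)-z'|\leq a$. This interval contains $N$ consecutive times $s_0+2\pi k$ at which $\e^{\I\varphi}=1$. On it, $\arg\omega(z_{i+1},z_i)=r^2h+O(h/T)$. If $jh$ is closest to $s_0+2\pi k$, then
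\[
z_j=z'+O(a),\qquad\Theta_j=\mathrm{const}+2\pi kr^2+O(N/T).
\]
As $N$ is prime and $0<Nr^2<N$, the numbers $kr^2$ run through all multiples of $1/N$ modulo one. Since $N/T\leq a$, the first assertion follows.

2. Fix $|\mu|\leq B$ and put $\lambda=\nu_\alpha+\mu$. The coefficient $\phi=\widehat{\cA_\alpha u}(\cdot,\lambda)$ satisfies
\begin{equation}\label{LS}
(1+G^\lambda w_1)\phi=\phi_0,\qquad\phi_0=G^\lambda\big(w_{2,\alpha}\widehat{\cR u}(\cdot,\mu)\big).
\end{equation}
We consider this equation on the union of the disjoint closed balls of radius $\rho$ about the points $z_{\xi,j}$. We use the supremum norm, after dividing on the ball $(\xi,j)$ by the weight
\[
W_{\xi,j}=\e^{-\sqrt K}\prod_{i=1}^{j-1}m|G^\lambda(z_{\xi,i+1},z_{\xi,i})|.
\]
Each factor equals $\exp(-D(z_{\xi,i+1},z_{\xi,i})+O(\sqrt P))$, where $D(z_{\xi,i+1},z_{\xi,i})\approx P$.

The function $1-|\omega|^2$ vanishes to second order on the diagonal. Hence the gradient of $|\omega(\Gamma(s+h)\xi,\Gamma(s)\xi)|^2$ in $\xi$ is $O(h^2)$. By \eqref{G1}, the logarithm of each factor has gradient $O(P)$ in $\xi$. Therefore
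\begin{equation}\label{Lip}
\Big|\log\frac{W_{\xi',j'}}{W_{\xi,j}}\Big|\lesssim PT\Delta,\qquad\Delta:=|j-j'|+\frac{|\xi-\xi'|}h.
\end{equation}

3. Write $G^\lambda w_1=\mathcal N+\mathcal N'$, where $\mathcal N$ consists of the blocks leading from a ball $(\xi,j)$ to the ball $(\xi,j+1)$. By \eqref{G1}, $G^\lambda$ is constant on each pair of distinct balls, up to a factor $1+O(K^{-7})$. So the blocks of $\mathcal N$ have norm $1+O(K^{-7})$. Since $\mathcal N^J=0$, all powers of $\mathcal N$ have norm at most $2$. We claim that
\begin{equation}\label{rest}
\|\mathcal N'\|\leq\e^{-\sqrt P/2}.
\end{equation}
There are at most $K^C$ balls, so it suffices to estimate each block separately. Consider the block leading from $(\xi',j')$ to $(\xi,j)$.

Suppose first that $\Delta\geq T^6$, which is always the case if $\xi\neq\xi'$. The distance between the two centres is at least $T^{-2}h|j-j'|$, and also at least $|\xi-\xi'|/4-Ch|j-j'|$. Thus it is $\gtrsim T^{-2}h\Delta$, and $D\gtrsim PT^{-4}\Delta^2\geq PT^2\Delta$. By \eqref{Lip}, the block has norm at most $\e^{-P}$.

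Suppose next that $\xi=\xi'$ and $j\leq j'$. The weights decrease along a wire, so the block has norm $O(\|w_1\|_\infty)=O(K^Cm)$.

There remains the case $\xi=\xi'$ and $2\leq k:=j-j'<T^6$. Put $D_0=D(z_{\xi,j'+1},z_{\xi,j'})$. Since $T^6h\|\Gamma''\|=o(1)$, formula \eqref{D} gives
\[
D(z_{\xi,j},z_{\xi,j'})=(1+o(1))k^2D_0,\qquad\log(W_{\xi,j'}/W_{\xi,j})=(1+o(1))kD_0.
\]
So the block has norm at most $\e^{-cP}$. This proves \eqref{rest}.

4. We turn to $\phi_0$. We claim that for all $y'\in\mathcal Y$, $\xi\in\Xi$ and $j\geq2$,
\begin{equation}\label{entry}
D(z_{\xi,j},y')+\log(W_{\xi,j}/W_{\xi,1})\geq D(z_{\xi(y'),1},y')+cP.
\end{equation}
The right side is $O(PT^{12})$, and the logarithm is $O(Pj)$. If $j\geq T^9$, then $D(z_{\xi,j},y')\gtrsim PT^{-4}j^2\geq PT^5j$, which suffices. If $j<T^9$ and $|y'-r\xi|\geq T^{10}h$, then $D(z_{\xi,j},y')\gtrsim PT^{20}$, which also suffices.

In the remaining case $z_{\xi,j}=(r-jh)\xi$, and the cubic error in \eqref{D} is $O(PT^{30}h)=o(1)$. Radial and tangential directions are orthogonal for $Q$. Hence
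\[
D(z_{\xi,j},y')=D(z_{\xi,1},y')+(j^2-1)P'+o(1),\qquad P'=\frac{\lambda h^2}{2(1-r^2)}\approx P,
\]
while $\log(W_{\xi,j}/W_{\xi,1})=-(j-1)(P'+O(\sqrt P))$. Now \eqref{entry} follows from the choice of $\xi(y')$.

By \eqref{entry}, \eqref{G2} and the definition of $m_{y'}$, the weighted norm of $\phi_0$ is at most $\e^{-cP}$ on all balls with $j\geq2$. On the balls with $j=1$ it is at most $K^C$, again by the choice of $\xi(y')$. Finally, the points of $\mathcal Y_\alpha\setminus\{y\}$ are at distance $\gtrsim T^7h$ from $z_1$, so their weighted contribution to the ball about $z_1$ is at most $\e^{-P}$. On that ball, \eqref{const} therefore gives
\[
\phi_0=m_yG^\lambda(z_1,y)\big(\widehat{\cR u}(y,\mu)+O(K^{-7})\big).
\]

5. By \eqref{LS} and \eqref{rest}, $\phi$ equals $\sum_{k<J}(-\mathcal N)^k\phi_0$ up to an error of weighted norm $K^C\e^{-\sqrt P/2}$. Evaluate this sum at $z_j$, and replace each kernel by its value at the centres of the balls. This causes a relative error $O(JK^{-7})$. Since $|\sigma_j(\mu)|\approx W_{\xi(y),j}$ by \eqref{G2}, we obtain \eqref{wire}.
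\end{proof}

The detectors turn information on the diagonal into information near the diagonal. Put $\rho_1=\exp(-\log^4K)$.

\begin{lemma}\label{lem detect}
Let $F$ be as in Proposition~\ref{prop}, with $\|F\|_{r+\rho}\leq1$ and $|\chi_\tau*F^\Delta|\leq\tau$ on $A$. Then $|F(x_0,x)|\leq\e^{-2S}$ whenever $x_0\in\mathcal X$ and $|x-x_0|\leq\rho_1^3$.
\end{lemma}

\begin{proof}
1. The ball of radius $\rho/4$ about $x_0$ lies in $E$, and on it $q$ equals $q_0:=m_*\chi_\beta(\cdot-x_0)$. The operator $Gq_0$ has norm $O(m_*\beta^{-2n-1})\leq(m_*\beta)^{1/2}$ on bounded functions. Set
\[
F_1=\big((1+Gq_0)\otimes(1+Gq_0)\big)F,\qquad u=F_1(x_0,\cdot).
\]
On this ball, $F_1$ is symmetric, differs from $F$ by $O(\beta)$, and is annihilated by $L$ in each variable.

Use the Cayley coordinates $(\zeta,s)$ centred at $x_0$, and consider the annulus $\rho_1/2\leq|\eta|^{1/2}\leq\rho_1$. Its distance from $x_0$ is $\gtrsim\rho_1^2$. Expand $(1+Gq_0)^{-1}$ to first order in each variable, and bound derivatives by (T1). On the annulus we get
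\[
F^\Delta=F_1^\Delta-2m_*G(\cdot,x_0)u+O(m_*\beta\rho_1^{-C}).
\]
The hypothesis and (T1) also give $|F^\Delta|\leq\tau\rho_1^{-C}\leq m_*\beta$ there. By \eqref{Cayley}, we conclude that
\begin{equation}\label{div}
\kappa u=|\eta|^nH+O(\beta^{1/2})\quad\text{on the annulus},\qquad H:=2^{n-1}\kappa^2F_1^\Delta/m_*.
\end{equation}

2. By (T1), $\kappa u$ and $H$ are holomorphic and bounded by $K^C/m_*$ on a complex ball of radius $K^{-C}$. Truncate their Taylor series at homogeneous degree $d=\lfloor S/\log^2K\rfloor$, where $s$ has degree two. For $|\eta|^{1/2}\leq\rho_1$ the error is at most $K^Cm_*^{-1}(K^C\rho_1)^d\leq\beta$.

Now dilate this set to $\{|\eta|\leq1\}$, and let $\Phi$ be the polynomial obtained from $\kappa u$. It is bounded by $C$ on $\{|\eta|\leq1\}$, and $\cL\Phi=0$ because $\cL$ is homogeneous. By \eqref{div}, there is a polynomial $\Psi$ of degree at most $d$ with $\Phi=|\eta|^n\Psi+O(\beta^{1/2})$ for $1/4\leq|\eta|\leq1$. On that set,
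\begin{equation}\label{square}
\Phi^2-(\eta\overline\eta)^n\Psi^2=O(\beta^{1/2}).
\end{equation}

3. Regard $\zeta,\overline\zeta,\eta$ as independent variables, with $\overline\eta=2\zeta\cdot\overline\zeta-\eta$. Let $\|\cdot\|_1$ be the sum of the moduli of the coefficients of a polynomial in these variables. In degree $O(d)$, this norm is equivalent, up to factors $C^d$, to the supremum on a fixed ball of $\Hn$ and to the supremum on the unit polydisc.

Write $\Phi=\sum_k\Phi_k(\zeta,\overline\zeta)\eta^k$. Setting $\eta=0$ in the polynomial \eqref{square}, we obtain $\|\Phi_0\|_1\leq C^d\beta^{1/4}$. In the present variables,
\[
\tfrac14\cL=\partial_\zeta\cdot\partial_{\overline\zeta}+(2\overline\zeta\cdot\partial_{\overline\zeta}+n)\partial_\eta .
\]
Thus $\cL\Phi=0$ reads
\[
(k+1)(2\overline\zeta\cdot\partial_{\overline\zeta}+n)\Phi_{k+1}=-\partial_\zeta\cdot\partial_{\overline\zeta}\,\Phi_k.
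\]
The operator on the left multiplies each monomial by a number that is at least one. Hence $\|\Phi_{k+1}\|_1\leq d^2\|\Phi_k\|_1$, and $\|\Phi\|_1\leq(Cd^2)^d\beta^{1/4}\leq\e^{-4S}$. It follows that $u$, and with it $F(x_0,\cdot)$, is $O(\e^{-4S})$ for $|\eta|^{1/2}\leq\rho_1$. This set contains the ball $|x-x_0|\leq\rho_1^3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
1. Suppose that \eqref{main} fails. Since $\|F\|_{r_-}\leq\|F\|_{r+\rho}$, we can normalize $F$ so that
\[
\|F\|_{r+\rho}=1,\qquad\|F\|_{r_+}\leq\e^K,\qquad\|\chi_\tau*F^\Delta\|_{L^\infty(A)}\leq\tau.
\]
If a linear functional of norm one for $\|\cdot\|_*$ is applied to one variable of $F$, the result is a solution of norm at most $4$ in the other. Hence the preceding linear estimates may be used in both variables at once.

Fix $y\in\mathcal Y_\alpha$ and $1\leq j\leq J$, and define
\[
H_1(t;x')=(\cA_\alpha\otimes\cR)F\big((z_j,t),x'\big),\qquad H_2(t;x')=(\cR\otimes\cA_\alpha)F\big((z_j,t),x'\big).
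\]
Let $|z'-z_j|\leq\rho_1^4$, and let $s$ be real with $|s|\leq\rho_1^4$. By \eqref{Born}, the function $t\mapsto F((z_j,t),(z',t+s))$ is within $O(\e^{-2S})$ of a trigonometric polynomial of degree $o(K^2)$. The frequencies of this polynomial lie in the disjoint intervals of radius $2B$ about $0$ and the points $\pm\nu_{\alpha'}$. Its part with frequencies near $\nu_\alpha$ is $-\e^{-S}(H_1+H_2)(t;z',t+s)$.

By Lemma~\ref{lem detect}, the polynomial is $O(\e^{-2S})$ at $\lceil K^2\rceil$ equally spaced points. So all its coefficients are $O(\e^{-2S})$, and for every $t$,
\begin{equation}\label{sum}
|(H_1+H_2)(t;z',t+s)|\leq\e^{-S/2}.
\end{equation}

2. We separate $H_1$ from $H_2$ by making $s$ complex. Fix $t$ and $z'$. As functions of $s$, both terms have $O(B)$ nonzero Fourier coefficients, each of size $O(1)$. The frequencies of $H_1$ lie in $[-B,B]$, and those of $H_2$ lie in $[\nu/2,2\nu]$.

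Put $R_0=S/(\nu\log^5K)$. For $|s|\leq2R_0$, the sum is bounded by $CB\exp(4S/\log^5K)$. By \eqref{sum} and (T2), it is at most $\exp(-cS/\log^4K)$ for $|s|\leq R_0$. On the other hand, $|H_2|\leq CB\e^{-\nu R_0/8}$ if $\im s\geq R_0/4$. Therefore
\begin{equation}\label{tiny}
|H_1(t;z',t+s)|\leq\exp(-S/\log^6K)\qquad\text{if }|z'-z_j|,\ |s-\I R_0/2|\leq\rho_1^4.
\end{equation}

3. For fixed $t$, the function $(z',t',t'')\mapsto H_1(t;z',t'+\I t'')$ is annihilated by
\[
L-\partial_{t'}^2-\partial_{t''}^2+w_1.
\]
This operator is in divergence form. It is uniformly elliptic, because $\partial_{t'}$ is transversal to the contact distribution. On a ball of radius $O(a)$ about $(z_j,t,R_0/2)$, estimate \eqref{growth} bounds the function by
\[
CB\exp(CK\sqrt a/\ell+CBa)\leq\exp(K^{1-3\varepsilon/2}).
\]
Apply (T3) to its real and imaginary parts, with $R_1=\rho_1^4$ and $R_2=4C_1a$. Then $\theta\approx\log^{-4}K$. Using \eqref{tiny}, interior elliptic estimates and $R_0=o(a)$, we obtain
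\begin{equation}\label{near}
|H_1(t;x')|\leq\exp(-S/\log^{11}K)\qquad\text{if }|x'-(z_j,t)|\leq2C_1a.
\end{equation}

4. Now let $y\in\mathcal Y_\alpha$, $t_0\in\R$ and $x'=(z',t')\in\Sigma$ be arbitrary. By Lemma~\ref{lem wire}, we can choose $j$ so that $(z_j,\Theta_j)$ is within $C_1a$ of $(z',t_0-t')$. With $t_1=t_0-\Theta_j$, this means $|x'-(z_j,t_1)|\leq C_1a$.

The solution $u=(1\otimes\cR)F(\cdot,x')$ satisfies $\|u\|_*\lesssim1$. By \eqref{wire},
\[
\phi(t):=\e^{-\I\nu_\alpha(t+\Theta_j)}H_1(t;x')=\sum_{|\mu|\leq B}\sigma_j(\mu)\,\e^{\I\mu(t+\Theta_j)}\Big(\widehat{\cR u}(y,\mu)+O(K^{-5})\Big).
\]
This function is $O(B)$ for complex $t$ with $|t-t_1|\leq4/B$, and \eqref{near} bounds it on the real diameter of that disc. By (T2) and Cauchy's estimate,
\[
|\phi^{(k)}(t_1)|\leq k!\,B^k\exp(-cS/\log^{11}K),\qquad k\geq0.
\]
Let $\mathcal P$ be the Taylor polynomial of $1/\sigma_j$ at zero of degree $d'=\lfloor K^{1-3\varepsilon/2}\rfloor$. By \eqref{sigma}, its $k$-th coefficient is at most $(3B)^{-k}\exp(CK^{1-2\varepsilon})$, and $|\mathcal P\sigma_j-1|\leq K^{-5}$ on $[-B,B]$. Hence
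\begin{align*}
|\cR u(y,t_0)|&\leq|\mathcal P(-\I\partial_t)\phi(t_1)|+O(BK^{-5})\\
&\leq2\,d'!\exp\big(CK^{1-2\varepsilon}-cS/\log^{11}K\big)+O(BK^{-5})=o(1).
\end{align*}
By \eqref{Born}, it follows that $F((y,t_0),x')=o(1)$, uniformly in $y\in\mathcal Y$, $t_0\in\R$ and $x'\in\Sigma$. Applying \eqref{sample} in the first variable and then in the second, we get $\|F\|_{r+\rho}=o(1)$. This contradicts the normalization.
\end{proof}

\subsection{Removal of the scattered field}

\begin{proof}[Proof of Theorem~\ref{thm cloak}]
1. Follow $\mathcal C$ by a unitary map that puts the omitted point outside $E(1/2)$. Then $E(1/2)$ corresponds to a compact subset of $\Hn$, and the interior of $E(1/4)$ corresponds to a nonempty open subset. Left translations and dilations can place the former inside any nonempty open set, or make the latter contain any bounded set. By \eqref{Cayley}, the transfer multiplies potentials by a fixed smooth positive function. So it suffices to prove both parts for $L$ on $\Sp$, with $Z=E(1/2)$ and $U$ the interior of $E(1/4)$. In part (a) we put $M_0=1$ and assume $\|f\|_\infty\leq\min(1,c_0/4)$. Constants may now depend on $M_0$.

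Let $j_0$ be large, and for $j\geq j_0$ put
\[
r_j=\frac12-\frac1j,\qquad K_j=(3/2)^j.
\]
Then $r_{j+1}-r_j\geq(\log K_j)^{-3}$. Let $p_j,A_j,\tau_j$ be given by Proposition~\ref{prop} for $K=K_j$ and the shell $r_j<|z|<r_{j+1}$. Choose a smooth $\psi_0\geq0$ that vanishes near $E(1/4)$ and equals one near the complement of the interior of $E(1/3)$. Choose a smooth $\psi_1\geq0$ that is supported in $1/4<|z|<1/3$ and equals one on the support of $\nabla\psi_0$. We define
\[
q=M\psi_1+\sum_{j\geq j_0}p_j,
\]
where $M\geq0$ will be fixed in step 4. The series converges in every $C^k$, and its sum tends to zero in every $C^k$ as $j_0\to\infty$. No constant below depends on $M$.

2. Let $v$ be supported in $Z$, with $q+v\geq-c_0/2$ and $\|v\|_\infty\leq M_0+1$. For real solutions $u,u'$ of $(L+q)u=0$ near $Z$, put
\[
\cS_vu=u-G_{q+v}(vu),\qquad\cT_v(u,u')=\int v\,(\cS_vu)\,u'.
\]
Then $(L+q+v)\cS_vu=0$, the form $\cT_v$ is symmetric, and
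\begin{equation}\label{inverse}
u=\cS_vu+G_q(v\cS_vu).
\end{equation}
If $v$ is supported in $E(r)$, then $\cS_v$ and its inverse are uniformly bounded for the supremum norm on $E(r)$.

Suppose that $v+g$ satisfies the same conditions as $v$. The resolvent identity gives the first formula below, and \eqref{inverse} together with the symmetry of $G_q$ gives the second:
\begin{equation}\label{increment}
\begin{gathered}
\cS_{v+g}=\cS_v-G_{q+v+g}\,g\,\cS_v,\\
\cT_{v+g}(u,u')=\cT_v(u,u')+\int g\,(\cS_{v+g}u)(\cS_vu').
\end{gathered}
\end{equation}
We regard $\cT_v$ as a linear functional on the space $\mathcal F$ of finite symmetric sums $F=\sum u_i\otimes u_i'$ of real solutions of $(L+q)u=0$ near $Z$.

3. Starting from $v_{j_0}=f$, we construct potentials $v_j$ supported in $E(r_j)$ such that
\begin{equation}\label{induct}
|\cT_{v_j}(F)|\leq\e^{-K_j}\|F\|_{r_j},\qquad F\in\mathcal F.
\end{equation}
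The case $j=j_0$ is treated in step 4. Assume \eqref{induct} for some $j$, and put $F_j=(\cS_{v_j}\otimes\cS_{v_j})F$. In the $j$-th shell we have $q+v_j=p_j$, so Proposition~\ref{prop} applies to $F_j$. It gives
\[
|\cT_{v_j}(F)|\leq C\e^{-K_j}\tau_j^{-1}\|\chi_{\tau_j}*F_j^\Delta\|_{L^\infty(A_j)}+C\e^{-2K_j}\|F\|_{r_{j+1}}.
\]
By the Hahn--Banach and Riesz theorems, there is a real measure $\mathfrak m_j$ on $A_j$, of total variation at most $C\e^{-K_j}\tau_j^{-1}$, such that $g_j=\chi_{\tau_j}*\mathfrak m_j$ satisfies
\[
\Big|\cT_{v_j}(F)+\int g_jF_j^\Delta\Big|\leq C\e^{-2K_j}\|F\|_{r_{j+1}},\qquad F\in\mathcal F.
\]
The function $g_j$ is smooth and supported in the $j$-th shell, and
\begin{equation}\label{gj}
\|g_j\|_{C^k}\leq C_k\exp\big(-K_j+(k+2n+2)K_j^{1-\varepsilon/2}\big).
\end{equation}
Put $v_{j+1}=v_j+g_j$. For large $j_0$, \eqref{gj} shows that $v_{j+1}$ satisfies the conditions of step 2. By \eqref{increment},
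\[
|\cT_{v_{j+1}}(F)|\leq C\big(\e^{-2K_j}+\|g_j\|_\infty^2\big)\|F\|_{r_{j+1}}\leq\e^{-3K_j/2}\|F\|_{r_{j+1}},
\]
provided that $j_0$ is large in terms of $n$ and $M_0$. This is \eqref{induct} for $j+1$.

4. It remains to start the induction. We have $|\cT_f(F)|\leq C\|f\|_\infty\|F\|_{1/4}$. In part (a) we take $M=0$ and $\delta'=c\,\e^{-K_{j_0}}$, and \eqref{induct} follows for $j=j_0$.

In part (b) we take $M$ large. For a suitable constant $C_2$ we have $(L+q)(\psi_0+C_2/M)\geq0$. By the maximum principle, every solution satisfies
\[
\sup_{E(1/4)}|u|\leq\frac{C_2}M\sup_{E(r_{j_0})}|u|.
\]
Thus $\|F\|_{1/4}\leq(C_2/M)^2\|F\|_{r_{j_0}}$. For large $M$ this gives \eqref{induct} with $j=j_0$, for all $f$ with $0\leq f\leq M_0$.

5. By \eqref{gj}, $g=\sum_jg_j$ is smooth and supported in $Z\setminus U$. In part (a), the bound $\|q\|_{C^k}+\|g\|_{C^k}\leq\delta$ holds once $j_0$ is large. Put $v=f+g$. By \eqref{increment} and \eqref{induct}, $\cT_v=\lim_j\cT_{v_j}=0$ on $\mathcal F$. Since $\cT_v$ is symmetric, it vanishes on every pair of solutions.

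Let $u$ be a solution on an open set containing $Z$, and let $\phi$ be a test function supported in that set and away from $Z$. Then $G_q\phi$ is a solution near $Z$, so \eqref{inverse} gives
\[
\int\phi\,(u-\cS_vu)=\cT_v(u,G_q\phi)=0.
\]
Hence $\cS_vu=u$ outside $Z$, which is \eqref{imitate}.
\end{proof}

\section{Non-uniqueness for potentials and conductivities}

The Dirichlet-to-Neumann map of a positive conductivity $\gamma$ is defined as in \eqref{DN}, using the form $\int_\Omega\gamma\nabla_Hu\cdot\nabla_H\phi'$.

\begin{theorem}[Failure of uniqueness]\label{thm Calderon}
Let $n\geq1$, let $\Omega\subset\Hn$ be a bounded domain, and let $k\geq0$ and $\delta>0$.

{\rm(a)} There are distinct real $q_1,q_2\in C_c^\infty(\Omega)$ with $\|q_i\|_{C^k}\leq\delta$ whose Dirichlet-to-Neumann maps are well defined and equal.

{\rm(b)} There are distinct positive conductivities $\gamma_1,\gamma_2\in1+C_c^\infty(\Omega)$ with $\|\gamma_i-1\|_{C^k}\leq\delta$ whose Dirichlet-to-Neumann maps are equal.
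\end{theorem}

\begin{proof}
1. Apply Theorem~\ref{thm cloak}(a) with $Z\subset\Omega$ and with a nonzero $f$ that is small in $C^k$. Put $q_1=q$ and $q_2=q+f+g$. These potentials differ on $U$, and they can be made as small in $C^k$ as we wish. By the Poincar\'e inequality on $S_0^{1,2}(\Omega)$, both Dirichlet problems are then uniquely solvable. By \eqref{imitate}, the two solutions with given boundary data agree outside $Z$. The pairing \eqref{DN} does not change if $\phi'$ is modified so as to vanish near $Z$. Hence $\Lambda_{q_1}=\Lambda_{q_2}$.

2. Let $\mathcal K$ be convolution with the fundamental solution of $-\cL$ \cite{Fo}. That solution is locally integrable, so $\mathcal K$ maps $C^k$ functions supported in $Z$ boundedly into $C^k$ on any bounded set. A Neumann series gives a solution of $\phi_1=1-\mathcal K(q_1\phi_1)$ that is close to $1$ in $C^k(\overline\Omega)$. It satisfies $(-\cL+q_1)\phi_1=0$.

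Let $\phi_2$ be the solution for $q_2$ that equals $\phi_1$ outside $Z$. Since $\phi_2-\phi_1$ has compact support, we have $\phi_2=1-\mathcal K(q_2\phi_2)$. So $\phi_2$ is close to $1$ as well. Choose $\vartheta\in C_c^\infty(\Omega)$ equal to one near $Z$, and put
\[
\gamma_i=\big(1+\vartheta(\phi_i-1)\big)^2.
\]
These conductivities agree outside $Z$. Near $Z$ we have $\gamma_i=\phi_i^2$ and
\[
\operatorname{div}_H(\gamma_i\nabla_Hu)=\phi_i(\cL-q_i)(\phi_iu).
\]
By \eqref{imitate}, every solution for $\gamma_1$ therefore agrees outside $Z$ with a solution for $\gamma_2$. As in step 1, the Dirichlet-to-Neumann maps coincide. Finally, $\gamma_1\neq\gamma_2$, because $q_i=\cL\sqrt{\gamma_i}/\sqrt{\gamma_i}$ on $U$.
\end{proof}

\end{document}
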